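\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{a4wide}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage{url,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}

\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\coker}{coker}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sol}{\mathcal{L}}

\title{Links and lower bounds in cubical spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Jockusch's lower bound conjecture: every cubical $d$-polytope with $d\ge4$, and more generally every cubical normal $(d-1)$-pseudomanifold, satisfies $2f_1\ge (d+1)f_0-2^d$. This gives tight lower bounds on all face numbers, and equality holds only for stacked cubical spheres. The inequality follows from a stronger one, $g_2^c(X)\ge g_2(\lk_vX)$, which is a cubical counterpart of the Link Conjecture for flag spheres. For cubical spheres with embedded hyperplanes we prove the cubical generalized lower bound conjecture in all degrees $i\ge2$, together with its link and equator versions.
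\end{abstract}

\maketitle

\section{Introduction}

The generalized lower bound theorem asserts that simplicial polytopes and spheres have nonnegative $g$-vectors \cite{Stanley,Adiprasito,PP}. Flag spheres and cubical spheres each have a conjectured analog of it. The flag analog is due to Gal \cite{Gal}. It extends the Charney--Davis conjecture \cite{CD}, which arose from a question on Euler characteristics of cubical manifolds. Chudnovsky and Nevo \cite{CN} suggested deriving it from monotonicity: the $\gamma$-vector of a flag sphere should dominate that of every vertex link, and of every equator. Here we follow this suggestion on the cubical side, where the role of $\gamma$ is played by Adin's vector $g^c$, recalled in Section~\ref{sec:prelim}.

\begin{conjecture}[Adin \cite{Adin}, Babson--Billera--Chan \cite{BBC}]\label{conj:GLBC}
If $X$ is the boundary complex of a cubical $d$-polytope, or more generally a cubical $(d-1)$-sphere, then $g_i^c(X)\ge0$ for $1\le i\le d/2$.
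\end{conjecture}

These inequalities would be best possible \cite{BBC,AKN}. The case $i=1$ says that $f_0\ge 2^d$. It was proved by Blind and Blind \cite{BB} for polytopes, and by Klee \cite{Klee} for pseudomanifolds. The case $i=2$ is the cubical form of Barnette's lower bound theorem \cite{Barnette}, and was posed in 1993.

\begin{conjecture}[Jockusch \cite{Jockusch}]\label{conj:LBC}
Every cubical $d$-polytope with $d\ge4$ satisfies
\[g_2^c=2f_1-(d+1)f_0+2^d\ge0.\]
\end{conjecture}

For $d=5$ this follows from the Dehn--Sommerville relations and the simplicial lower bound theorem, see \cite{Klee}. To our knowledge it was open for every other $d\ge4$. Our main result proves it, in the form of a link inequality.

\begin{theorem}[Link inequality]\label{thm:link}
Let $X$ be a cubical normal $(d-1)$-pseudomanifold, $d\ge4$. Then for every vertex $v$,
\[g_2^c(X)\ \ge\ g_2(\lk_vX)\ \ge\ 0.\]
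\end{theorem}

Call a cubical $(d-1)$-sphere \emph{stacked} if it is an iterated connected sum, along facets, of boundaries of $d$-cubes. These spheres bound the capped polytopes of \cite{Jockusch}, and they are the only extremal examples.

\begin{theorem}\label{thm:equality}
A cubical normal $(d-1)$-pseudomanifold $X$, $d\ge4$, satisfies $g_2^c(X)=0$ if and only if it is a stacked cubical sphere.
\end{theorem}

Put $\alpha_i=\binom{d-1}{i-1}$ for $1\le i\le d-2$, and $\alpha_{d-1}=d-2$. Summing the simplicial lower bound theorem over vertex links then yields:

\begin{corollary}[Cubical lower bound theorem]\label{cor:LBT}
Let $X$ be a cubical normal $(d-1)$-pseudomanifold, $d\ge4$, and let $1\le i\le d-1$. Then
\[f_i(X)\ \ge\ 2^{d-i}\binom di+2^{-i}\left(\binom di+\alpha_i\right)\bigl(f_0(X)-2^d\bigr),\]
with equality if and only if $X$ is a stacked cubical sphere.
\end{corollary}

When $d$ is odd, the Dehn--Sommerville relations give $g^c_{(d-1)/2}(X)=\sum_v g_{(d-1)/2}(\lk_vX)$. So Conjecture~\ref{conj:GLBC} now holds in full for $d\le5$ and for $d=7$.

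The proof of Theorem~\ref{thm:link} uses a generic linear system with $(d+1)f_0$ unknowns and $2f_1$ equations. We show that a solution which vanishes on one facet vanishes everywhere, so the solutions form a space of dimension at most $2^d$. The use of rigidity for lower bounds, and the simplicial link inequality for $g_2$, are due to Kalai \cite{Kalai}. Bounding a solution space by propagation of zeros is a familiar device in bootstrap percolation, see e.g.\ \cite{HHQ}. The point here is that each step of the propagation is justified by its own specialization of the coefficients, which turns it into a rigidity problem for one vertex link. These specializations need not be compatible with each other.

For $i\ge3$ our argument does need compatible coefficients. A \emph{hyperplane} of $X$ is a class of the equivalence relation on edges generated by being opposite in a square. Say that $X$ has \emph{embedded hyperplanes} if no hyperplane contains two edges with a common endpoint. This holds for all subcomplexes of cubes, such as boundaries of cubical zonotopes and of the neighborly cubical polytopes of \cite{JZ}, but not for all cubical polytopes \cite{SZ}. An embedded hyperplane is itself a cubical complex, of codimension $1$. We regard the spherical ones as the equators of $X$.

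\begin{theorem}\label{thm:higher}
Let $X$ be a cubical homology $(d-1)$-sphere with embedded hyperplanes, and let $2\le i\le d/2$. Then:
\begin{enumerate}[label=(\roman*)]
\item $g_i^c(X)\ge g_i(\lk_vX)\ge0$ for every vertex $v$;
\item if $i\le (d-1)/2$, then $g_i^c(X)\ge g_i^c(H)$ for every hyperplane $H$ that is a homology sphere.
\end{enumerate}
\end{theorem}

We do not know how to remove the assumption on hyperplanes for $i\ge3$, so Conjecture~\ref{conj:GLBC} remains open in general. The first open case is $g_3^c\ge0$ for $d=6$. We make no claim about the flag conjectures of \cite{Gal,CN} themselves.

\textbf{Outline.} Section~\ref{sec:prelim} fixes notation and states the simplicial results we use. Theorem~\ref{thm:link} is proved in Section~\ref{sec:link}, and Theorem~\ref{thm:equality} and Corollary~\ref{cor:LBT} in Section~\ref{sec:equality}. Section~\ref{sec:higher} contains the proof of Theorem~\ref{thm:higher}.

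\section{Preliminaries}\label{sec:prelim}

\subsection{Cubical complexes}
Let $X$ be a finite regular CW complex in which each closed cell, together with its faces, is isomorphic to a cube. The \emph{link} $\lk_vX$ of a vertex $v$ has an $(i-1)$-simplex for each $i$-face containing $v$. We call $X$ a \emph{cubical complex} if its graph is simple and all its vertex links are simplicial complexes. Thus a face is determined by one of its vertices together with its edges at that vertex. The usual definition, in which any two faces meet in a face, is more restrictive. The wider class is convenient because it is closed under the cutting used in Section~\ref{sec:equality}.

The vertices of $\lk_vX$ are the edges at $v$, and we also identify them with the neighbors of $v$. An edge $uu'$ of $\lk_vX$ corresponds to a square with vertices $v,u,w,u'$ in cyclic order. We call $w$ the \emph{corner} of $uu'$.

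Let $e=vv'$ be an edge. If another edge $f$ at $v$ spans a square with $e$, the \emph{transport} of $f$ along $e$ is the edge opposite to $f$ in this square. The transport of $e$ is $e$ itself. Transport identifies the star of $e$ in $\lk_vX$ with the star of $e$ in $\lk_{v'}X$.

A pure simplicial complex is a \emph{normal pseudomanifold} if each ridge lies in exactly two facets and the link of each face of codimension at least $2$, including the empty face, is connected. A cubical complex is a \emph{normal $(d-1)$-pseudomanifold} if it is connected and all its vertex links are normal $(d-2)$-pseudomanifolds. Any two of its facets are then joined by a sequence of facets in which consecutive ones share a ridge. A cubical complex is a \emph{homology $(d-1)$-sphere} if it has the $\F_2$-homology of $S^{d-1}$ and all its vertex links are simplicial $\F_2$-homology $(d-2)$-spheres.

The \emph{connected sum} of two cubical $(d-1)$-complexes is formed by removing a facet from each and identifying the two boundaries by an isomorphism.

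\subsection{$f$-, $h$- and $g$-vectors}
Write $f_i$ for the number of $i$-faces. For a simplicial complex $\Delta$ of dimension $d-2$, define $h(\Delta)$ by
\[\sum_i h_i(\Delta)t^i=\sum_i f_{i-1}(\Delta)t^i(1-t)^{d-1-i},\]
and put $g_0=1$ and $g_i=h_i-h_{i-1}$. Thus $g_1=f_0-d$ and $g_2=f_1-(d-1)f_0+\binom d2$.

For a cubical complex $X$ of dimension $d-1$, Adin's $h$-vector \cite{Adin} is determined by
\[h_0^c=2^{d-1},\qquad h_i^c+h_{i+1}^c=\sum_v h_i(\lk_vX).\]
Put $g_i^c=h_i^c-h_{i-1}^c$ for $i\ge1$. Equivalently,
\begin{equation}\label{eq:gc}
g_i^c(X)=\sum_{n=0}^{i-1}(-1)^{i-1-n}\sum_v g_n(\lk_vX)+(-1)^i2^d .
\end{equation}
In particular $g_1^c=f_0-2^d$ and $g_2^c=2f_1-(d+1)f_0+2^d$.

\subsection{Rigidity and the Lefschetz property}
A \emph{missing face} of a simplicial complex is a minimal nonface. In dimension $d-2$, a missing face with $d-1$ vertices is a \emph{missing facet}. A stacked simplicial $(d-2)$-sphere has missing faces of sizes $2$ and $d-1$ only, unless it is the boundary of a simplex. It has a missing facet whenever it has more than $d$ vertices.

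We call a graph \emph{rigid} if it is generically infinitesimally rigid in $\R^{d-1}$.

\begin{theorem}[\cite{Kalai,Fogelsanger,Tay}]\label{thm:simplicial}
Let $\Delta$ be a simplicial normal $(d-2)$-pseudomanifold with $n$ vertices, $d\ge4$. Then:
\begin{enumerate}[label=(\roman*)]
\item the graph of $\Delta$ is rigid, and so $g_2(\Delta)\ge0$;
\item $f_{i-1}(\Delta)\ge\binom di+\alpha_i(n-d)$ for $1\le i\le d-1$, with equality for stacked spheres;
\item if $g_2(\Delta)=0$, then $\Delta$ is a sphere, and it is stacked when $d\ge5$.
\end{enumerate}
\end{theorem}

The edges of a facet are independent in the rigidity matroid. So by (i) they lie in a rigid spanning subgraph that omits exactly $g_2(\Delta)$ edges of $\Delta$. We use rigidity in the following form.

\begin{lemma}\label{lem:cone}
Let $\Gamma$ be a rigid graph, $\tau$ a set of $d-1$ of its vertices, and $(p_u)$ generic vectors in $\R^d$ indexed by the vertices. If vectors $m_u\in\R^d$ satisfy
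\[\langle p_u,m_u\rangle=0\ \ \text{for all }u,\qquad \langle p_{u'},m_u\rangle+\langle p_u,m_{u'}\rangle=0\ \ \text{for all edges }uu',\]
and $m_u=0$ for $u\in\tau$, then $m_u=0$ for all $u$.
\end{lemma}

\begin{proof}
The equations say that $(m_u)$ is an infinitesimal motion of the cone over $\Gamma$ whose apex is fixed at the origin. By the cone lemma \cite{Whiteley}, this cone is infinitesimally rigid in $\R^d$. So $m_u=Sp_u$ for a skew-symmetric matrix $S$. As $S$ kills $d-1$ independent vectors and has even rank, $S=0$.
\end{proof}

The next theorem is needed only in Section~\ref{sec:higher}.

\begin{theorem}[\cite{PP,APP,KX}]\label{thm:lefschetz}
Let $\Delta$ be a simplicial $\F_2$-homology $(d-2)$-sphere and $k$ a field of characteristic $2$. Let $\theta_1,\dots,\theta_d$ be linear forms in the face ring $k[\Delta]$ whose coefficients are algebraically independent over $\F_2$. Then $\theta_1,\dots,\theta_{d-1}$ is a regular sequence, and on $A=k[\Delta]/(\theta_1,\dots,\theta_{d-1})$ the map $\theta_d\colon A_n\to A_{n+1}$ is injective for $n\le d/2-1$. In particular $\dim (A/\theta_dA)_n=g_n(\Delta)$ for $n\le d/2$.
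\end{theorem}

\section{The link inequality}\label{sec:link}

In this section and the next, $X$ is a cubical normal $(d-1)$-pseudomanifold and $d\ge4$.

For each \emph{ordered} pair $(u,w)$ of adjacent vertices choose a vector $a_{uw}\in\R^d$, so that all the coordinates of all these vectors are algebraically independent over $\mathbb Q$. To each vertex $u$ attach unknowns $\varphi_u\in\R$ and $\psi_u=(\psi_{u,1},\dots,\psi_{u,d})\in\R^d$, and consider the equations
\[E_{uw}:\qquad \varphi_w-\varphi_u=\langle a_{uw},\psi_u\rangle .\]
One may think of $\varphi$ as a function and of $\psi$ as its gradient. There are $(d+1)f_0$ scalar unknowns and $2f_1$ equations. Let $\Sol$ be the space of solutions. We say that $(\varphi,\psi)$ \emph{vanishes at} $u$ if $\varphi_u=0$ and $\psi_u=0$.

\begin{lemma}\label{lem:local}
Let $v$ be a vertex and $\Gamma$ a rigid spanning subgraph of the graph of $\lk_vX$. Suppose that $(\varphi,\psi)$ satisfies
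\begin{itemize}
\item $E_{vu}$ and $E_{uv}$, for every neighbor $u$ of $v$, and
\item $E_{uw}$ and $E_{u'w}$, for every edge $uu'$ of $\Gamma$ with corner $w$.
\end{itemize}
If $(\varphi,\psi)$ vanishes at $v$ and at $d-1$ neighbors of $v$, then it vanishes at all neighbors of $v$.
\end{lemma}

\begin{proof}
The equations $E_{vu}$ give $\varphi_u=0$ for every neighbor $u$. The other equations then give
\begin{equation}\label{eq:local}
\langle a_{uv},\psi_u\rangle=0,\qquad \langle a_{uw},\psi_u\rangle-\langle a_{u'w},\psi_{u'}\rangle=0 .
\end{equation}
Regard \eqref{eq:local} as a linear system in those $\psi_u$ that are not assumed to vanish. We need its matrix to have independent columns. By genericity it is enough to check this for one choice of the coefficients.

The ordered pairs $(u,v)$, $(u,w)$, $(u',w)$ that index the coefficients in \eqref{eq:local} are all distinct. Indeed $w\ne v$, and a square is determined by its two edges $uv$ and $uw$ at $u$. So we may prescribe these coefficients independently. Take generic vectors $p_u\in\R^d$ for the neighbors $u$ of $v$, order the two ends of each edge $uu'$ of $\Gamma$, and put
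\[a_{uv}=p_u,\qquad a_{uw}=p_{u'},\qquad a_{u'w}=-p_u .\]
Now \eqref{eq:local} is the system of Lemma~\ref{lem:cone}, which has only the zero solution.
\end{proof}

\begin{lemma}\label{lem:spread}
Let $S$ be a set of vertices that contains all vertices of some ridge, and in which every vertex has at least $d-1$ neighbors in $S$. A solution with $\varphi_u=\psi_{u,d}=0$ for all $u\in S$ is zero. In particular $\dim\Sol\le2|S|$.
\end{lemma}

\begin{proof}
Let $u\in S$. The equations $E_{uw}$ with $w\in S$ show that $\psi_u$ is orthogonal to $d-1$ generic vectors. As $\psi_{u,d}=0$, we get $\psi_u=0$. So the solution vanishes on $S$. By Lemma~\ref{lem:local} and Theorem~\ref{thm:simplicial}(i), it also vanishes at all neighbors of vertices of $S$.

If $R$ is a ridge of a facet $F$, then every vertex of $F$ lies in $R$ or has a neighbor in $R$. Hence the solution vanishes on some facet $F$. Every vertex of $F$ has $d-1$ neighbors in $F$, so the same argument shows that the solution vanishes on each facet that shares a ridge with $F$. Repeating this, it vanishes on all facets.
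\end{proof}

Taking for $S$ the vertex set of a facet gives
\[(d+1)f_0-2f_1\le\dim\Sol\le2^d,\]
which already proves Conjecture~\ref{conj:LBC}. For the link inequality we show that some equations can be spared.

\begin{proof}[Proof of Theorem~\ref{thm:link}]
Fix a facet $F$ containing $v$. Choose a rigid spanning subgraph $\Gamma$ of $\lk_vX$ that contains the edges of the simplex $\lk_vF$ and omits exactly $g_2(\lk_vX)$ edges.

Let $uu'$ be an omitted edge, with corner $w$. The edges $uw$ and $u'w$ do not both lie in $F$. Otherwise the square they span would be a face of $F$, and $uu'$ would lie in $\lk_vF$. Choose the notation so that $uw$ is not an edge of $F$, and delete the equation $E_{uw}$. As in the proof of Lemma~\ref{lem:local}, different edges of $\lk_vX$ give disjoint pairs of equations. So we have deleted $g_2(\lk_vX)$ equations. None of them is listed in Lemma~\ref{lem:local} for $v$ and $\Gamma$, and each partner equation $E_{u'w}$ is retained.

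Let $(\varphi,\psi)$ solve the retained equations and satisfy the $2^d$ conditions $\varphi_x=\psi_{x,d}=0$, $x\in F$. The equations along the edges of $F$ show that it vanishes on $F$. By Lemma~\ref{lem:local} it vanishes at all neighbors of $v$. For an omitted edge $uu'$, the equation $E_{u'w}$ now gives $\varphi_w=0$, so the deleted equation $E_{uw}$ holds as well. Thus $(\varphi,\psi)\in\Sol$, and it is zero by Lemma~\ref{lem:spread}. Comparing the numbers of conditions and unknowns,
\[2f_1-g_2(\lk_vX)+2^d\ge(d+1)f_0 .\]
Finally, $g_2(\lk_vX)\ge0$ by Theorem~\ref{thm:simplicial}(i).
\end{proof}

\section{The case of equality}\label{sec:equality}

We look for the boundary of a missing $(d-1)$-cube in $X$, and then cut along it. If $g_2^c(X)=0$, then by Theorems~\ref{thm:link} and~\ref{thm:simplicial}(iii) all vertex links are spheres, and they are stacked when $d\ge5$. Equality also restricts every subsystem of our equations. Call $\varphi_x$ and $\psi_{x,d}$, for $x$ a vertex of a facet $F$, the \emph{initial unknowns} of $F$.

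\begin{lemma}\label{lem:count}
Suppose $g_2^c(X)=0$. Then $\dim\Sol=2^d$. Moreover, suppose that $m$ of the equations involve only a set of $M$ scalar unknowns, and that this set includes $r$ initial unknowns of one facet. Then $M-m\ge r$.
\end{lemma}

\begin{proof}
We have $2^d=(d+1)f_0-2f_1\le\dim\Sol\le2^d$. So the equations are linearly independent, and by Lemma~\ref{lem:spread} the initial unknowns of any facet are coordinates on $\Sol$. The solutions of the $m$ equations in the $M$ unknowns form a space of dimension $M-m$. It contains the projection of $\Sol$, whose dimension is at least $r$.
\end{proof}

\begin{lemma}\label{lem:develop}
Let $r\ge4$. Let $\mathcal F$ be a family of pairs $(v,\tau)$, where $\tau$ is a set of $r$ edges at $v$ all of whose proper subsets are faces of $\lk_vX$. Suppose that $\mathcal F$ is nonempty and closed under transporting $\tau$ along any of its members. Then there is a map $\iota\colon\partial[0,1]^r\to X$ that sends each face isomorphically onto a face, and sends each vertex together with its $r$ edges to a member of $\mathcal F$.
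\end{lemma}

\begin{proof}
Consider members of $\mathcal F$ with an ordering $e_1,\dots,e_r$ of their edges, and let $\sigma_i$ be the transport along $e_i$. Each $\sigma_i$ is an involution. For distinct $i,j,l$ the edges $e_i,e_j,e_l$ span a $3$-cube, and inside it one sees that $\sigma_i\sigma_j$ and $\sigma_j\sigma_i$ have the same effect on these three edges. So the $\sigma_i$ commute, and $(\mathbb Z/2)^r$ acts. An orbit defines $\iota$ on the vertices and edges of $[0,1]^r$. For $I\subsetneq\{1,\dots,r\}$, the transports $\sigma_i$, $i\in I$, move the edges $e_i$, $i\in I$, through all vertices of the cube that these edges span. This defines $\iota$ on the proper faces.
\end{proof}

\begin{proposition}\label{prop:missing}
Suppose that $g_2^c(X)=0$ and that some vertex $v$ has degree greater than $d$. Then $X$ has a subcomplex $\Sigma\cong\partial[0,1]^{d-1}$ such that, at each vertex $x$ of $\Sigma$, the edges of $\Sigma$ form a missing facet of $\lk_xX$.
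\end{proposition}

\begin{proof}
\textbf{Case} $d\ge5$. Let $\mathcal F$ consist of all pairs $(x,\tau)$ with $\tau$ a missing facet of $\lk_xX$. It is nonempty, as $\lk_vX$ is stacked and has more than $d$ vertices.

Let $\tau'$ be the transport of $\tau$ along a member $e=xx'$. The subsets of $\tau'$ that contain $e$ are faces of $\lk_{x'}X$, except for $\tau'$ itself. In particular all proper subsets of $\tau'\setminus\{e\}$ are faces. This set has size $d-2$, which is not the size of a missing face in a stacked $(d-2)$-sphere, so it is a face. Hence $\tau'$ is a missing facet.

Lemma~\ref{lem:develop} with $r=d-1$ gives a map $\iota$. Its set $S$ of image vertices satisfies the assumptions of Lemma~\ref{lem:spread}, so $2^d=\dim\Sol\le2|S|$. Thus $\iota$ is injective on vertices. It is also injective on the faces at each vertex, so it is an embedding.

\textbf{Case} $d=4$. All vertex links are $2$-spheres. Let $U$ be the set of neighbors of $v$, and $n=|U|\ge5$. For $u\in U$ let $n_u$ be its degree in $X$ and $m_u$ its degree in $\lk_vX$. Put $N=\sum_u n_u$, and note that $\sum_u m_u=6n-12$. We apply Lemma~\ref{lem:count} twice, with a fixed facet $F$ containing $v$.

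First take the equations $E_{vu},E_{uv}$ for $u\in U$, and $E_{uw},E_{u'w}$ for each of the $3n-6$ edges $uu'$ of $\lk_vX$ with corner $w$. These are $8n-12$ equations. They involve the unknowns at $v$ and at $U$, and $\varphi_w$ at the corners. These are at most $5(n+1)+3n-6=8n-1$ unknowns, including $11$ initial unknowns of $F$. So Lemma~\ref{lem:count} is tight, and we conclude:
\begin{itemize}
\item[$(*)$] The $3n-6$ corners are distinct and lie outside $U\cup\{v\}$. No two vertices of $U$ are adjacent. A vertex other than $v$ with more than one neighbor in $U$ is a corner, and has exactly two neighbors in $U$.
\end{itemize}
Indeed, a failure of $(*)$ would lower the number of unknowns, or let us add one equation with no new unknown, or two equations with one new unknown.

Let $Z$ be the set of vertices at distance $2$ from $v$. By $(*)$,
\[1+|U|+|Z|=1+n+(N-n)-(3n-6)=N-3n+7.\]
Call a square \emph{outer} if it contains a vertex of $U$ but not $v$. By $(*)$, its vertices in cyclic order are $u,z,w,z'$, with $u\in U$, $z,z'\in Z$ and $w\notin U\cup\{v\}$. The outer squares at $u$ are the edges of $\lk_uX$ that avoid $v$. So their total number is
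\[q=\sum_{u\in U}(3n_u-6-m_u)=3N-12n+12.\]

Form a graph $\mathcal G$ that has, for each outer square $u,z,w,z'$, an edge joining the ordered pairs $(z,w)$ and $(z',w)$. A pair $(z,w)$ lies in at most one outer square for each neighbor of $z$ in $U$. Hence $\mathcal G$ has maximum degree at most $2$, and if $(z,w)$ has degree $2$ then $z$ is a corner. There are no parallel edges, since $zw$ and $z'w$ span only one square. Say $\mathcal G$ consists of $p$ paths and $c$ cycles. It has $q+p$ vertices, and $w$ is constant on each component.

Now take all equations $E_{xy}$ with $x\in U\cup\{v\}$, all $E_{zu}$ with $z\in Z$ and $u\in U$, and all $E_{zw}$ with $(z,w)$ a vertex of $\mathcal G$. Their number is
\[(n+N)+(N-n)+(q+p)=5N-12n+12+p.\]
They involve the unknowns at $v$, $U$ and $Z$, and at most one further unknown $\varphi_w$ for each component of $\mathcal G$. These are at most $5(N-3n+7)+p+c$ unknowns. They include all initial unknowns of $F$, except possibly $\psi_{x,4}$ at the vertex $x$ opposite to $v$. Lemma~\ref{lem:count} gives $23-3n+c\ge15$, that is, $c\ge3n-8$.

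On the other hand, an edge in a cycle of $\mathcal G$ is an outer square $u,z,w,z'$ in which $z$ and $z'$ are corners. It is therefore an edge of $\lk_uX$ between two of the $m_u$ neighbors of $v$ in that link. The neighbors of a vertex in a planar graph induce an outerplanar graph. So the cycles of $\mathcal G$ have at most
\[\sum_{u\in U}(2m_u-3)=9n-24\]
edges in total. It follows that $c=3n-8$ and that all the cycles are triangles.

A triangle of $\mathcal G$ consists of three outer squares, at vertices $u_1,u_2,u_3\in U$, with a common vertex $w$. Their remaining vertices are the corners of $u_1u_2$, $u_2u_3$ and $u_3u_1$. Together with the three squares at $v$, they form a subcomplex $\Sigma\cong\partial[0,1]^3$. The $3$-cycle $u_1u_2u_3$ of $\lk_vX$ determines $\Sigma$. As $3n-8>2n-4=f_2(\lk_vX)$, one of these $3$-cycles is a missing facet. For the corresponding $\Sigma$, the three edges at any other vertex also form a missing facet. Indeed, if they spanned a cube, then by transport the edges of $\Sigma$ would span this cube at every vertex of $\Sigma$, including $v$.
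\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equality}]
The boundary of the $d$-cube has $g_2^c=0$. The boundary of a $(d-1)$-cube has $2^{d-1}$ vertices and $(d-1)2^{d-2}$ edges, so its contribution to $2f_1-(d+1)f_0$ is $-2^d$. Hence $g_2^c$ is additive under connected sums, and it vanishes on stacked spheres.

For the converse, let $g_2^c(X)=0$. We use induction on the number of facets.

Suppose first that all degrees equal $d$. Then all links are boundaries of simplices, and $g_2^c=0$ reads $f_0=2^d$. Lemma~\ref{lem:develop} with $r=d$ gives a map $\partial[0,1]^d\to X$ that is an isomorphism on vertex links. It is onto since $X$ is connected, and it is an isomorphism since $f_0=2^d$.

Otherwise take $\Sigma$ from Proposition~\ref{prop:missing}. At each vertex $x$ of $\Sigma$, the missing facet divides $\lk_xX$ into two balls, and adding it to either ball gives a simplicial sphere. So $\Sigma$ is locally two-sided. As $\Sigma\cong S^{d-2}$ is simply connected, it is two-sided. Cut $X$ along $\Sigma$, and attach a $(d-1)$-cube to each of the two copies of $\Sigma$. The resulting complex $X'$ has a simple graph and simplicial spheres as vertex links. It has at most two components, and each is a cubical normal pseudomanifold. The faces of $\Sigma$ have been doubled, so
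\[2f_1(X')-(d+1)f_0(X')=-2^d-2^d .\]
By Theorem~\ref{thm:link}, $X'$ must have two components, each with $g_2^c=0$. Each has at least $d$ facets, and together they have two more facets than $X$. So both have fewer facets than $X$, and they are stacked by induction. Their connected sum is $X$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:LBT}]
Every $i$-face has $2^i$ vertices. By Theorem~\ref{thm:simplicial}(ii),
\begin{align*}
2^if_i(X)=\sum_v f_{i-1}(\lk_vX)&\ge\binom di f_0+\alpha_i(2f_1-df_0)\\
&=\binom di f_0+\alpha_i\bigl(f_0-2^d+g_2^c(X)\bigr).
\end{align*}
The bound follows from Theorem~\ref{thm:link}. Equality forces $g_2^c(X)=0$, so $X$ is stacked by Theorem~\ref{thm:equality}. Conversely, a stacked cubical sphere has $g_2^c=0$ and stacked vertex links, so it attains equality.
\end{proof}

\section{Embedded hyperplanes}\label{sec:higher}

Let $X$ be a cubical homology $(d-1)$-sphere with embedded hyperplanes, $d\ge4$. We realize $g_i^c(X)$ as the dimension of a cokernel, by comparing two filtrations of a Koszul complex. This is in the spirit of the skeletal complexes of \cite{TWW} and the partition complex of \cite{AY}.

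Let $k$ be a field of characteristic $2$. Assign to each edge $e$ a vector $a(e)\in k^d$, so that $a$ is constant on hyperplanes and, at each vertex, the coordinates of the vectors of the incident edges are algebraically independent over $\F_2$. Since the hyperplanes are embedded, this can be done by taking $d$ indeterminates for each hyperplane.

Consider the graded vector space
\[C=\bigoplus_v k[\lk_vX],\]
where $k[\lk_vX]$ has a variable $x_e$ for each edge $e$ at $v$. The support of a nonzero monomial at $v$ spans a face of $X$. If the monomial is divisible by $x_e$, let $s_e$ denote its transport to the other end of $e$. For a monomial $m$ at $v$ put
\[\partial m=\sum_{e\ni v}(1+s_e)(x_em),\qquad \theta_jm=\sum_{e\ni v}a_j(e)\,x_em\quad(1\le j\le d).\]
The transports in the different directions of a cube are commuting involutions, so $\partial^2=0$ in characteristic $2$. As $a$ is constant on hyperplanes, $\partial$ commutes with each $\theta_j$. Hence $\partial$ induces a differential on
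\[G=G(X)=C/(\theta_1,\dots,\theta_d)C=\bigoplus_v G^v,\qquad G^v=k[\lk_vX]/(\theta_1,\dots,\theta_d).\]

\begin{lemma}\label{lem:cohomology}
$H^n(C,\partial)\cong H^n(X;k)$ for all $n$.
\end{lemma}

\begin{proof}
Filter $C$ by the dimension of the face spanned by a monomial. The graded piece of a face $Q$ is the tensor product of $\dim Q$ copies of the complex $xk[x]\otimes k^2$ with differential $x(1+s)$, where $s$ swaps the two coordinates. This complex has one-dimensional cohomology, spanned by $x\otimes(1,1)$. So the cohomology of the piece of $Q$ is spanned by the element $c_Q$, the sum over the vertices $w$ of $Q$ of the squarefree monomial that spans $Q$ at $w$. We have $\partial c_Q=\sum c_{Q'}$, summed over the faces $Q'\supset Q$ of dimension $\dim Q+1$. Thus the $c_Q$ span a copy of the cellular cochain complex of $X$, and its inclusion in $C$ is a quasi-isomorphism.
\end{proof}

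\begin{proposition}\label{prop:coker}
For $2\le i\le d/2$ we have $g_i^c(X)=\dim\coker(\partial\colon G_{i-2}\to G_{i-1})$.
\end{proposition}

\begin{proof}
Let $\Lambda$ be the exterior algebra on $\varepsilon_1,\dots,\varepsilon_d$. Put $K=C\otimes\Lambda$, with differential $\partial+\kappa$, where $\kappa$ is the Koszul differential $\varepsilon_j\mapsto\theta_j$. Grade $K$ by the degree in $C$. Both $\partial$ and $\kappa$ raise this degree by one, and each $K_n$ is finite dimensional.

Filter $K$ by exterior degree. By Lemma~\ref{lem:cohomology}, the first page of the spectral sequence is $H^*(X;k)\otimes\Lambda$. It has dimension $2^d$ in degree $0$ and vanishes in degrees $1,\dots,d-2$. Therefore
\begin{equation}\label{eq:HK}
\dim H^0(K)=2^d,\qquad H^n(K)=0\quad\text{for }1\le n\le d-2 .
\end{equation}

Let $K'$ be the kernel of the chain map $K\to G$ that sends each $\varepsilon_j$ to zero. Filter $K'$ by the sum of the degree and the exterior degree, which $\kappa$ preserves and $\partial$ raises. The first page is now the Koszul homology of $\theta_1,\dots,\theta_d$ on $C$ in positive exterior degree. By Theorem~\ref{thm:lefschetz}, its part of degree $n$ is the direct sum over $v$ of the kernels of $\theta_d$ on $\bigl(k[\lk_vX]/(\theta_1,\dots,\theta_{d-1})\bigr)_n$, and these vanish for $n\le d/2-1$. So $H^n(K')=0$ for $n\le d/2-1$, and $H^n(G)\cong H^n(K)$ for $n\le d/2-2$.

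With \eqref{eq:HK}, this gives an exact sequence
\[0\to k^{2^d}\to G_0\to G_1\to\dots\to G_{i-2}\to G_{i-1}.\]
By Theorem~\ref{thm:lefschetz}, $\dim G_n=\sum_v g_n(\lk_vX)$ for $n\le d/2$. So the cokernel of the last map has the dimension given in \eqref{eq:gc}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:higher}]
(i) Compose $\partial\colon G_{i-1}\to G_i$ with the projection to $G^v_i$. Since $\partial^2=0$, this map factors through the cokernel in Proposition~\ref{prop:coker}. It is onto: a nonzero monomial $x_em$ at $v$ is the component at $v$ of $\partial m'$, where $m'$ is the transport of $m$ along $e$. Hence
\[g_i^c(X)\ge\dim G_i^v=g_i(\lk_vX).\]

(ii) The $(n-1)$-faces of $H$ are the $n$-faces of $X$ that contain an edge of $H$. The link in $H$ of a vertex $e=vv'$ is the link of $e$ in $\lk_vX$. The graph of $X$ is bipartite, as $H^1(X;\F_2)=0$, so the graph of $H$ is simple. The hyperplanes of $H$ are embedded because those of $X$ are.

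Define $\pi\colon C(X)\to C(H)\otimes k[x]$ as follows. If $v$ lies on an edge $e\in H$, which is then unique, let $\pi$ be the restriction from $k[\lk_vX]$ to the face ring $k[\lk_eH]\otimes k[x_e]$ of the star of $e$, with $x=x_e$. At all other vertices let $\pi$ be zero. Then $\pi$ is onto.

A monomial has nonzero image exactly when the face it spans lies in a face containing an edge of $H$. This condition is invariant under transport. Consider a term $(1+s_f)(x_fm)$ of $\partial m$ that meets the condition. If $f\in H$, its two summands have the same image and cancel. Otherwise they map to the term of $\partial\pi(m)$ that corresponds to $f$. So $\pi$ is a chain map.

Now divide by $\theta_1,\dots,\theta_d$, and use $\theta_d$ to eliminate $x$. Write $a(H)$ for the common vector of the edges of $H$. The remaining $d-1$ forms on $C(H)$ have coefficients
\[a_j(f)-a_j(H)\,a_d(f)/a_d(H),\qquad 1\le j\le d-1.\]
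These are constant on the hyperplanes of $H$ and algebraically independent at each vertex of $H$. So $\pi$ induces a surjective chain map $G(X)\to G(H)$, and hence a surjection between the cokernels of $G_{i-2}\to G_{i-1}$. By Proposition~\ref{prop:coker}, applied to $X$ and to $H$, these have dimensions $g_i^c(X)$ and $g_i^c(H)$.
\end{proof}

\end{document}
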